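\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Jets of the stable norm and rigidity of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stable norm of a Riemannian two-torus records the lengths of its
shortest closed geodesics. We show that a smooth metric is flat as soon
as its stable norm has contact of sufficiently high finite order with a
Euclidean norm in one arbitrary direction. In particular, flatness is
determined by the lengths of shortest closed geodesics in any open cone
of homotopy classes. No closeness to a flat metric is assumed. We also
solve the realization problem for finite jets of the stable norm at a
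rational direction. Besides positivity and convexity they obey exactly
one restriction, a differential inequality of fourth order, which
becomes an equality only for flat metrics.
\end{abstract}

\section{Introduction}

At large distances a periodic Riemannian metric in the plane looks like
a norm. If $g$ is a metric on $\T=\R^2/\Z^2$ and $d$ is the distance of
its lift to $\R^2$, this {\it stable norm} is
\begin{equation}
\|h\|=\lim_{t\to+\infty}\frac{d(0,th)}{t}\,.
\end{equation}
For $h\in\Z^2$ it equals the length of the shortest closed geodesic in
the class $h$. Half its square is Mather's $\beta$-function, and its unit
ball is the effective front of homogenization theory. Throughout the
paper metrics are of class $C^\infty$, and a norm is called Euclidean
if it comes from some scalar product.

The inverse problem asks which norms arise in this way and what they
tell about the metric. Its first half is stated, for example, as
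Question 1 in \cite{TY}. The classical restrictions are due to Bangert
\cite{B88,B94} and, for twist maps, to Mather \cite{M90}. The stable norm
is strictly convex and is differentiable at irrational directions. It
is differentiable at a rational direction if and only if the shortest
closed geodesics of this direction foliate the torus (see also
\cite{MS}). Together with Hopf's theorem \cite{Hopf}, this shows that a
metric whose stable norm is Euclidean {\it in all directions} is flat.
Related questions in higher dimensions are studied in
\cite{BI94,BI95,MNS,Ng}.

The argument through Hopf's theorem needs the whole norm, since
conjugate points have to be excluded along every geodesic. On the other
hand, Makover, Parlier and Sutton \cite{MPS} showed that stable norms are
dense among strictly convex norms, and that any strictly convex norm can
be matched on a given finite set of homotopy classes. This leaves two
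local questions. Does a small piece of the norm recognize a flat metric?
Are there any restrictions on its higher derivatives? The closest
results we know concern other systems. For convex billiards an
inequality between the first Marvizi--Melrose invariants singles out the
disk \cite{MM,Sib}. For analytic twist maps, rigidity properties of jets
of the $\beta$-function and of its restriction to a KAM set have been
studied recently in \cite{He,FKT}.

In this paper we answer the first question, and we answer the second one
completely for finite jets at a rational direction.

\begin{itemize}
\item[]{\bf Theorem 1.} Let $g$ be a metric on $\T$. Suppose that for
some Euclidean norm $|\cdot|$ and some vector $h_0\neq0$
\begin{equation}\label{contact}
\|h\|=|h|+o\bigl(|h-h_0|^{m}\bigr),\qquad h\to h_0,
\end{equation}
where $m=4$ if the direction of $h_0$ is rational and $m=20$ otherwise.
Then $g$ is flat.
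\end{itemize}

Thus $g$ is flat if its shortest closed geodesics have the same lengths
as those of a flat metric for all classes in some open cone, however
narrow. In the language of homogenization, the effective front of a
smooth non-constant periodic speed contains no arc of an ellipse
centered at the origin.

To state the second result, take the rational direction to be that of
the first vector of a basis $e_1,e_2$ of $\Z^2$ and set
$N(s)=\|e_1+se_2\|$.

\begin{itemize}
\item[]{\bf Theorem 2.} (a) If $N$ is differentiable at $s=0$, then it
has an asymptotic expansion $N(s)\sim\sum_{k\ge0}N_ks^k/k!$ with
$N_0>0$, $N_2>0$ and
\begin{equation}\label{Delta}
\Delta:=4N_0N_3^2-3N_0N_2N_4-9N_2^3\ \ge\ 0 .
\end{equation}
Equality holds if and only if $g$ is flat.

(b) For any $n\ge4$, any real numbers $N_0,\dots,N_n$ with $N_0>0$,
$N_2>0$ and $\Delta>0$ are the first coefficients of this expansion for
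some metric on $\T$.
\end{itemize}

Part (a) contains the rational case of Theorem 1, and part (b) shows that
$o$ cannot be replaced by $O$ in that case.

Both theorems rest on one observation. Solutions of the eikonal equation
form a family of closed 1-forms. At each point of the torus these forms
lie on a circle, while the integrals of their wedge products are known
from the stable norm. A suitable combination of these integrals is a sum
of squares. At a rational direction we obtain it from a formal power
series. At an irrational direction no invariant torus is available in
advance. There we use finite differences, together with an estimate for
the angle between minimal rays whose directions are Farey neighbors.

\section{Calibrating functions and rays}

Here we collect standard facts, which can be found in
\cite{B88,B94,Fa}. We identify $H^1(\T,\R)$ with the space of constant
covectors $p=(p_1,p_2)$ and write $p\wedge p'=p_1p_2'-p_2p_1'$. The norm
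dual to the stable norm is
\begin{equation}\label{dual}
\|p\|^*=\inf_{[\omega]=p}\ \max_{\T}|\omega|_g ,
\end{equation}
the infimum being taken over smooth closed forms. Let $B$ be its unit
ball. Two cohomologous forms differ by the differential of a function
and so agree at its critical points. Hence every smooth closed form
satisfies
\begin{equation}\label{minmax}
\min_\T|\omega|_g\le\|[\omega]\|^*\le\max_\T|\omega|_g .
\end{equation}

A {\it ray} (a {\it line}) is a unit speed geodesic in $\R^2$, defined on
$[0,\infty)$ (on $\R$), which minimizes length between any two of its
points. Distinct rays from one point do not meet again. A ray which has
two points in common with a line lies on this line.

For each $p\in\p B$ there is a {\it calibrating function} $u$ of class
$p$, also called a weak KAM solution. It is 1-Lipschitz with respect to
$d$, the difference $u(x)-p\cdot x$ is periodic, and from every point
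$x$ there starts a ray $\gamma$ with $u(\gamma(t))=u(x)+t$. Curves along
which $u$ grows at unit rate are said to be calibrated by $u$. We need
the following properties.
\begin{itemize}
\item[(i)] The Hessian of $u$ is bounded below in the sense of
distributions, by a constant depending only on $g$. Where $u$ is
differentiable, the calibrated ray is unique and starts with the
velocity $\nabla u$. In particular $|du|_g=1$ almost everywhere.
\item[(ii)] A calibrated ray which meets a calibrated line lies on it.
\item[(iii)] If $p\cdot h=\|h\|\ne0$, then $\gamma(t)/t\to h/\|h\|$ for
every calibrated ray. This follows from the strict convexity of the
stable norm.
\item[(iv)] Each primitive class $k\in\Z^2$ contains a closed geodesic of
length $\|k\|$. If $p\cdot k=\|k\|$, all lifts of such a geodesic are
lines calibrated by $u$.
\end{itemize}

Let $u,u'$ be calibrating functions of classes $p,p'$, and let
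$\theta(x)$ be the counterclockwise $g$-angle from $\nabla u$ to
$\nabla u'$. With $dA$ the area form of $g$, we have
\begin{equation}\label{bilinear}
\int_\T\sin\theta\,dA=\int_\T du\wedge du'=p\wedge p' .
\end{equation}
The idea of comparing the gradients of calibrating functions with the
dual unit ball through such integrals goes back to Burago and Ivanov
\cite{BI94,BI95}.

\section{Rational directions}

In this section we prove part (a) of Theorem 2. A normal form of second
order near a torus filled by periodic orbits appears in \cite{AABZ}. Our
inequality comes from the term of fourth order.

\subsection{Adapted coordinates}

Let $N$ be differentiable at $0$ and put $\ell=N(0)$, $c=N'(0)$. By
Bangert's theorem the closed geodesics of class $e_1$ and length $\ell$
foliate $\T$. Their lifts are lines, so $x+e_1$ is never in the cut locus
of $x$, and their unit tangent field $X$ is smooth. By (iv), a
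calibrating function $t$ of class $(\ell,c)$ has gradient $X$.

The flow of $X$ is a free circle action. Hence there is a smooth function
$y$ on $\R^2$ without critical points, constant along $X$ and such that
$[dy]=(0,1)$. The pair $(t,y)$ is a global coordinate system, in which
\begin{equation}\label{metric}
g=dt^2+\frac{dy^2}{\lambda}\,,\qquad |dS|_g^2=S_t^2+\lambda S_y^2
\end{equation}
with a positive function $\lambda$ on $\T$. Replacing $y$ by $Y(y)$, where
$Y(y+1)=Y(y)+1$, multiplies $\lambda$ by $Y'^2$. We use this freedom to
make the average of $\lambda$ over each closed geodesic $y=\mbox{const}$
equal to one constant $\Lambda$. The average over $\T$ with respect to
$dt\,dy$ will be denoted by $\av{\cdot}$.

\subsection{Formal solution of the eikonal equation}

We look for a formal solution of $S_t^2+\lambda S_y^2=1$ of the form
\begin{equation}
S=t+py+\sum_{k\ge2}p^kS_k ,
\end{equation}
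where $p$ is a scalar parameter and $S_k+a_kt$ is a function on $\T$ for
some constant $a_k$. The equations are $2\p_tS_2+\lambda=0$ and, for
$k\ge3$,
\begin{equation}\label{rec}
2\p_tS_k+2\lambda\,\p_yS_{k-1}
+\sum_{\substack{i+j=k\\ i,j\ge2}}
\bigl(\p_tS_i\,\p_tS_j+\lambda\,\p_yS_i\,\p_yS_j\bigr)=0 .
\end{equation}
Such an equation can be solved for $S_k$ exactly when the $t$-average of
the remaining terms does not depend on $y$. For $k=2$ this is our
normalization. For $k\ge3$ we may add a periodic function $f(y)$ to
$S_{k-1}$. This leaves the preceding equations intact and changes the
average by $2\Lambda f'(y)$, which is an arbitrary periodic function of
zero mean. So the solution exists to all orders.

Put $a(p)=\sum_{k\ge2}a_kp^k$. The class of $dS$ is
$(1-a(p))[dt]+p[dy]$. In terms of the new parameter $z=p-c\,a(p)$ it
reads
\begin{equation}\label{class}
[dS]=\bigl(\ell(1-b(z)),\ c+z\bigr),\qquad
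b(z)=\sum_{k\ge2}b_kz^k=a(p),
\end{equation}
where
\begin{equation}\label{ab}
b_2=a_2=\frac\Lambda2\,,\qquad b_3=a_3+2ca_2^2,\qquad
b_4=a_4+5ca_2a_3+5c^2a_2^3 .
\end{equation}

Truncating $dS$ after the power $z^n$, we get a smooth closed form
$\omega_z$ with $|\omega_z|_g=1+O(z^{n+1})$. By (\ref{minmax}), its class
lies within $O(z^{n+1})$ of $\p B$. Therefore (\ref{class}) is an
asymptotic expansion of $\p B$ at the point $(\ell,c)$. Since $b_2>0$ and
$B$ is convex, the maximum in $N(s)=\max_B(p_1+sp_2)$ is attained at
$z=O(s)$. It follows that $N$ has an asymptotic expansion, given by the
formal Legendre transform
\begin{equation}\label{legendre}
N(s)\sim\ell+cs+\max_z\bigl(sz-\ell\,b(z)\bigr).
\end{equation}
For fixed $\ell,c$ this is a bijection between the tuples
$(b_2,\dots,b_n)$ with $b_2>0$ and the tuples $(N_2,\dots,N_n)$ with
$N_2>0$. Its first terms are
$$
N_2=\frac1{2\ell b_2}\,,\qquad N_3=-\frac{3b_3}{4\ell^2b_2^3}\,,\qquad
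N_4=\frac1{\ell^3}\Bigl(\frac{27b_3^2}{8b_2^5}-\frac{3b_4}{2b_2^4}\Bigr).
$$
Substituting them in (\ref{Delta}) and using (\ref{ab}), we find
\begin{equation}\label{D}
\Delta=\frac{9D}{4\ell^3b_2^5}\,,\qquad
D:=b_4-\frac{b_2^2}2-\frac{5b_3^2}{4b_2}
=a_4-\frac{a_2^2}2-\frac{5a_3^2}{4a_2}\,.
\end{equation}
Note that this subsection applies to every metric of the form
(\ref{metric}).

\subsection{The inequality of fourth order}

Set $q=\p_yS_2$. The equations of orders two, three and four are
$$
\p_tS_2=-\frac\lambda2\,,\qquad \p_tS_3=-\lambda q,\qquad
\p_tS_4=-\lambda\,\p_yS_3-\frac{\lambda^2}8-\frac{\lambda q^2}2\,.
$$
The classes of $dS_2$ and $dS_3$ are both proportional to $[dt]$, so
$\int_\T dS_2\wedge dS_3=0$. This means that
$\av{\lambda\,\p_yS_3}=2\av{\lambda q^2}$. Averaging the equations, we
obtain
\begin{equation}\label{a34}
a_3=\av{\lambda q},\qquad
a_4=\frac18\av{\lambda^2}+\frac52\av{\lambda q^2},
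\end{equation}
and hence
\begin{equation}\label{squares}
D=\frac18\bigl\langle(\lambda-\Lambda)^2\bigr\rangle
+\frac52\Bigl\langle\lambda\Bigl(q-\frac{a_3}\Lambda\Bigr)^2\Bigr\rangle .
\end{equation}
Thus $\Delta\ge0$. If $\Delta=0$, then $\lambda$ is constant and $g$ is
flat. Conversely, for a flat metric $\lambda$ is constant and $q=0$, so
$\Delta=0$. This proves part (a) of Theorem 2. Every Euclidean norm is the
stable norm of a flat metric and therefore has $\Delta=0$, which gives
the rational case of Theorem 1.

The one-sided derivatives of the convex function $N$ at $0$, as well as
the numbers $N_k$, can be read off from the values $N(1/n)$,
$n\in\Z\setminus\{0\}$. So one sequence of homotopy classes is enough: if
$\|ne_1+e_2\|=|ne_1+e_2|+o(|n|^{-3})$ as $n\to\pm\infty$ for some
Euclidean norm, then $g$ is flat.

\section{Irrational directions}

We now assume (\ref{contact}) with $m=20$ at an irrational direction.
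Vectors and covectors of $\R^2$ are measured in the Euclidean norm from
(\ref{contact}). The notation $A\lesssim A'$ means $A\le CA'$ with $C$
depending only on $g$, on this norm and on $h_0$.

\subsection{Angles between rays}

Let $h(\alpha)$ be the Euclidean unit vector making the angle $\alpha$
with $h_0$, and let $p^0(\alpha)$ be the unit covector dual to it. Then
$$
\|h(\alpha)\|=1+o(\alpha^{20}),\qquad
p^0(\alpha)\wedge p^0(\beta)=M\sin(\beta-\alpha),
$$
where $M$ is the Euclidean area of $\T$. For each small $\alpha$ we fix
$p(\alpha)\in\p B$ with $p(\alpha)\cdot h(\alpha)=\|h(\alpha)\|$ and a
calibrating function $u_\alpha$ of this class. The norm is differentiable
at $h_0$, so $p(\alpha)\to p(0)$ as $\alpha\to0$. We also fix a
calibrating function $u_*$ of class $-p(0)$. Only countably many of these
functions will be used, and we work at the points where all of them are
differentiable.

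For $\alpha<\beta$ let $\theta(\alpha,\beta)\in(0,2\pi)$ be the
counterclockwise $g$-angle from $\nabla u_\alpha$ to $\nabla u_\beta$. It
is a function on $\T$. Rays from one point with different asymptotic
directions do not meet again, so their initial velocities have the same
cyclic order as their asymptotic directions. Hence
\begin{equation}\label{add}
\theta(\alpha,\beta)+\theta(\beta,\beta')=\theta(\alpha,\beta'),
\qquad\alpha<\beta<\beta' .
\end{equation}

Moreover, there is $c_0>0$ such that for all small $\alpha<\beta$
\begin{equation}\label{reflex}
\theta(\alpha,\beta)\le2\pi-c_0 .
\end{equation}
Indeed, $\nabla u_*$ lies in the complementary sector, so it is enough to
bound its angle with $\nabla u_\alpha$ from below. For small $\alpha$ the
class of $u_\alpha+u_*$ is small, and this function changes by at most
$C+T$ over a distance $T$. Fix $T>C+1$. If the angle were sufficiently
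small, the two rays would be within distance 1 of each other at time $T$.
Then $u_\alpha+u_*$ would grow by at least $2T-1>C+T$ along either of
them, a contradiction.

Formula (\ref{bilinear}) gives the integral of $\sin\theta$. Our next task
is to find the integral of $\theta$ itself.

\subsection{Farey neighbors}

\begin{itemize}
\item[]{\bf Proposition 1.} Let $k,k'$ be a basis of $\Z^2$ whose vectors
have the directions $h(\alpha)$, $h(\beta)$ with small $\alpha<\beta$.
Then
\begin{equation}\label{farey}
\int_\T\theta(\alpha,\beta)^3\,dA\ \lesssim\
\frac{|p(\beta)-p(\alpha)|}{\min(|k|,|k'|)}\,.
\end{equation}
\end{itemize}

The comparison with periodic minimizers used below is in the spirit of
Mather's estimate for the Peierls barrier \cite{M87}.

\paragraph{Proof.}
Write $u,u',p,p',\theta$ for $u_\alpha,u_\beta,p(\alpha),p(\beta)$,
$\theta(\alpha,\beta)$, and put $f=u'-u$. The function $f$ does not
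increase along curves calibrated by $u$ and does not decrease along curves
calibrated by $u'$. The numbers $\mu=(p-p')\cdot k$ and
$\mu'=(p'-p)\cdot k'$ are non-negative, so $p-p'$ vanishes on some
direction between $k$ and $k'$. The sine of the angle between $k$ and
$k'$ is $M/(|k||k'|)$, whence
\begin{equation}\label{mu}
\mu\lesssim\frac{|p-p'|}{|k'|}\,,\qquad
\mu'\lesssim\frac{|p-p'|}{|k|}\,.
\end{equation}

Let $\Gamma,\Gamma'$ be lifts of shortest closed geodesics of classes
$k,k'$, and let $v$ be their intersection point. The lines
$\Gamma_j=\Gamma+jk'$ are disjoint and calibrated by $u$. The lines
$\Gamma_i'=\Gamma'+ik$ are disjoint and calibrated by $u'$. Each
$\Gamma_i'$ meets each $\Gamma_j$ only at $v+ik+jk'$. These lines
therefore cut the plane into closed quadrilaterals
$C_{ij}=C_{00}+ik+jk'$, where $C_{00}$ has the vertices
$v$, $v+k$, $v+k+k'$, $v+k'$. The perimeter of $C_{00}$, and hence its
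diameter, is $\lesssim|k|+|k'|$.

Take $x\in C_{00}$ and let $\gamma,\gamma'$ be the rays from $x$
calibrated by $u,u'$. By (ii) the ray $\gamma$ stays between $\Gamma_0$
and $\Gamma_1$, and by (iii) it meets the side of $C_{00}$ going from
$v+k$ to $v+k+k'$. This side is calibrated by $u'$, so
$f(x)\ge f(v+k)$. In the same way $\gamma'$ gives $f(x)\le f(v+k')$. Thus\begin{equation}\label{cell}
f(v)-\mu\le f\le f(v)+\mu'\quad\mbox{on } C_{00}.
\end{equation}

The ray $\gamma$ cannot pass behind $\Gamma_0'$, because it would then
meet this line twice. Likewise $\gamma'$ cannot pass behind $\Gamma_0$. So
both rays lie in the quadrant $\Omega=\bigcup_{i,j\ge0}C_{ij}$. They divide
the plane into two regions. The complement of $\Omega$ is connected and
contains distant points in the direction $-k$. Hence the region which
lies counterclockwise from $\gamma$ to $\gamma'$ is contained in $\Omega$.

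Fix a small $r_0$, less than the injectivity radius, and let $W(x)$ be the
part of this region within distance $r_0$ of $x$. It is a geodesic sector
of angle $\theta(x)$, so $\theta(x)\lesssim\mbox{area}\,W(x)$. Any point
$x'\in W(x)$ belongs to a cell $C_{ij}$ with $i,j\ge0$ and
$|ik+jk'|\lesssim|k|+|k'|$. Since the angle between $k$ and $k'$ is acute,
$i|k|+j|k'|\lesssim|k|+|k'|$. By (\ref{cell}) and (\ref{mu}),
\begin{equation}\label{osc}
|f(x')-f(x)|\le(i+1)\mu+(j+1)\mu'\le\eta:=
\frac{C\,|p-p'|}{\min(|k|,|k'|)}\,,\qquad x'\in W(x).
\end{equation}
By periodicity this holds for almost all $x\in\R^2$.

It follows from (\ref{reflex}) that $\theta\lesssim2\sin(\theta/2)=|df|_g$.
We estimate one factor $\theta$ by the area of $W(x)$ and the other two by
$|df|^2$. Changing the order of integration and using periodicity and
(\ref{osc}), we get
\begin{equation}\label{fubini}
\int_\T\theta^3dA\ \lesssim\ \sup_{x'}
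\int_{\{x:\ d(x,x')<r_0,\ |f(x)-f(x')|\le\eta\}}|df|^2\,dx .
\end{equation}
In the rest of the proof, gradients and Laplacians are Euclidean. By (i)
and the Lipschitz bound, the Laplacians of $u$ and $u'$ are measures whose
total variation on balls of a fixed radius is uniformly bounded. So the
same is true of the Laplacian $\nu$ of $f$. Let $f_\eta$ be the function
$f-f(x')$ truncated at the levels $\pm\eta$, and let $\chi\ge0$ be a
standard cutoff equal to 1 where $d(\cdot,x')<r_0$. The integral on the
right of (\ref{fubini}) is at most
$$
\int\chi\,\nabla f_\eta\cdot\nabla f\,dx
=-\int f_\eta\,\nabla\chi\cdot\nabla f\,dx-\int f_\eta\,\chi\,d\nu
\ \lesssim\ \eta .
$$
This proves (\ref{farey}).

\subsection{The mean angle}

We claim that, uniformly for $-2\delta\le\alpha<\beta\le2\delta$ as
$\delta\to0$,
\begin{equation}\label{mean}
\begin{aligned}
\int_\T\theta(\alpha,\beta)\,dA&=M(\beta-\alpha)+o(\delta^5),\\
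\int_\T\sin\theta(\alpha,\beta)\,dA&=M\sin(\beta-\alpha)+o(\delta^5).
\end{aligned}
\end{equation}
By hypothesis, we can choose integers $Q=Q(\delta)\le\delta^{-6}$ such that
$$
Q\delta^5\to\infty,\qquad
\bigl|\,\|h(\alpha)\|-1\bigr|\le Q^{-4}\quad\mbox{for }|\alpha|\le4\delta .
$$
This is where the exponent 20 comes from. For $|\alpha|\le3\delta$ the
covector $\varepsilon(\alpha)=p(\alpha)-p^0(\alpha)$ satisfies
$$
|\varepsilon(\alpha)\cdot h(\alpha)|\le Q^{-4},\qquad
\varepsilon(\alpha)\cdot h(\alpha\pm Q^{-2})\le1+Q^{-4}-\cos Q^{-2}
\le2Q^{-4}.
$$
Hence $|\varepsilon(\alpha)|\lesssim Q^{-2}$. In view of (\ref{bilinear}),
this proves the second formula in (\ref{mean}).

To prove the first one, we may assume that the first coordinate of $h_0$
is positive. Let $\alpha_1<\alpha_2<\dots$ be all the angles in
$[-3\delta,3\delta]$ for which the slope of $h(\alpha_i)$ is a reduced
fraction with denominator $q_i\le Q$. By the elementary properties of
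Farey sequences, the primitive vectors of two consecutive directions form
a basis of $\Z^2$, and $q_i+q_{i+1}>Q$. The difference
$\alpha_{i+1}-\alpha_i$ is comparable to $1/(q_iq_{i+1})$, which lies
between $Q^{-2}$ and $Q^{-1}$. So
$|p(\alpha_{i+1})-p(\alpha_i)|\lesssim1/(q_iq_{i+1})$, and Proposition 1
yields
$$
\sum_i\int_\T\theta(\alpha_i,\alpha_{i+1})^3dA\ \lesssim\
\sum_i\frac1{q_iq_{i+1}\min(q_i,q_{i+1})}\ \lesssim\
\frac1Q\sum_i\frac1{q_i^2}\,.
$$
Fractions with denominators in $[R,2R)$ are at least $1/(4R^2)$ apart, so
the number of them in our interval is $\lesssim1+\delta R^2$. Summing over
dyadic $R$, we get $\sum q_i^{-2}\lesssim1+\delta\log Q\lesssim1$. Since
$0\le\theta-\sin\theta\le\theta^3$, formulas (\ref{add}) and
(\ref{bilinear}) now give
\begin{equation}\label{polygon}
\int_\T\theta(\alpha_i,\alpha_j)\,dA
=\sum_{i\le l<j}p(\alpha_l)\wedge p(\alpha_{l+1})+O(Q^{-1}).
\end{equation}

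Substitute $p=p^0+\varepsilon$ in this sum. It has $O(Q^2)$ terms, so the
part quadratic in $\varepsilon$ is $O(Q^{-2})$. The linear part consists of
two boundary terms and of
$\sum_l\varepsilon(\alpha_l)\wedge(p^0(\alpha_{l+1})-p^0(\alpha_{l-1}))$,
and is also $O(Q^{-2})$. What remains is
$M\sum_l\sin(\alpha_{l+1}-\alpha_l)=M(\alpha_j-\alpha_i)+O(Q^{-2})$. This
proves the first formula in (\ref{mean}), with error $O(Q^{-1})$, for the
angles $\alpha_i$. They are spaced at distances $O(Q^{-1})$, so the general
case follows from (\ref{add}) and the positivity of $\theta$.

\subsection{The limiting density}

We now derive a finite difference version of (\ref{squares}). For small
$\delta>0$ consider the function
\begin{align}
F(\varphi)&=\int_0^\varphi(\cos s-\cos\delta)(\cos s-\kappa)\,ds\notag\\
&=\Bigl(\frac12+\kappa\cos\delta\Bigr)\varphi
-(\kappa+\cos\delta)\sin\varphi+\frac14\sin2\varphi ,\label{F}
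\end{align}
where $\kappa$ is determined by the condition $F(\delta)=0$. Thus $\kappa$
is the mean of $\cos s$ over $[0,\delta]$ with the weight
$\cos s-\cos\delta$, and $\kappa\to1$ as $\delta\to0$.

The function $F$ is entire and odd, with double zeros at $\pm\delta$. The
entire function $F(\varphi)/(\varphi(\varphi^2-\delta^2)^2)$ tends as
$\delta\to0$ to $\varphi^{-5}\int_0^\varphi(1-\cos s)^2ds$, uniformly on
compact sets by the maximum principle. The limit is positive on $[0,\pi]$.
Hence for small $\delta$
\begin{equation}\label{Flow}
\varphi(\varphi^2-\delta^2)^2\lesssim F(\varphi),\qquad0\le\varphi\le\pi .
\end{equation}

Put $\theta_1=\theta(0,\delta)$, $\theta_2=\theta(\delta,2\delta)$ and
$\varphi=(\theta_1+\theta_2)/2$, $\psi=(\theta_1-\theta_2)/2$. Since
$\sin\theta_1+\sin\theta_2=2\sin\varphi\cos\psi$, we have
\begin{multline*}
F(\varphi)+(\kappa+\cos\delta)\sin\varphi\,(1-\cos\psi)\\
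=\Bigl(\frac12+\kappa\cos\delta\Bigr)\varphi
-(\kappa+\cos\delta)\frac{\sin\theta_1+\sin\theta_2}2+\frac14\sin2\varphi .
\end{multline*}
By (\ref{mean}), the integral of the right-hand side over $\T$ is
$MF(\delta)+o(\delta^5)=o(\delta^5)$. On the left-hand side
$|\psi|\le\varphi\le\pi-c_0/2$. Using (\ref{Flow}), we conclude that
\begin{equation}\label{key}
\int_\T\bigl(\varphi(\varphi^2-\delta^2)^2+\varphi\psi^2\bigr)\,dA
=o(\delta^5).
\end{equation}

Set $\rho_j=2^j\theta(0,2^{-j})$ and take $\delta=2^{-j}$. Then
$\varphi=\delta\rho_{j-1}$ and $\psi=\delta(\rho_j-\rho_{j-1})$. Since
$|\psi|^3\le\varphi\psi^2$, relation (\ref{key}) implies
$$
\int_\T\rho_{j-1}(\rho_{j-1}^2-1)^2\,dA\to0,\qquad
\int_\T|\rho_j-\rho_{j-1}|^3\,dA=o(4^{-j}).
$$
So $\rho_j$ converges in $L^3$, and by Fatou's lemma its limit is the
indicator function ${\bf 1}_E$ of a set $E\subset\T$. By (\ref{mean}), the
area of $E$ is $M>0$.

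The closed forms $2^j(du_{2^{-j}}-du_0)$ differ from $\rho_j*du_0$ by
$O(2^{-j}\rho_j^2)$, where $*$ is the Hodge star of $g$. They therefore
converge in $L^1$ to ${\bf 1}_E*du_0$, and this form is closed. In other
words, with $X=\nabla u_0$,
\begin{equation}\label{closed}
\int_E df(X)\,dA=0\quad\mbox{for every Lipschitz function $f$ on $\T$}.
\end{equation}

\subsection{Vanishing of the curvature}

We use two known theorems. A compactly supported probability measure on
the tangent bundle of $\T$ is called closed if $df(v)$ has zero mean for
every smooth $f$. If such a measure minimizes the mean of
$\frac12|v|_g^2-p\cdot v$ among closed measures, then it is invariant under
the geodesic flow \cite{Man,FS}, and its support is a Lipschitz graph over
a closed subset of $\T$ \cite{M91}.

Consider the image of ${\bf 1}_E\,dA/M$ under the map $x\mapsto(x,X(x))$,
and let $p=p(0)$. This measure is closed by (\ref{closed}). Taking
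$f=u_0-p\cdot x$ in (\ref{closed}), we see that the mean of $p\cdot v$ is 1.
So the mean of $\frac12|v|_g^2-p\cdot v$ is $-\frac12$, which by
(\ref{dual}) is the least possible value. Hence the measure is invariant.

The projection $\mathcal M$ of its support is thus a closed union of
disjoint complete geodesics. Their velocity field is Lipschitz on
$\mathcal M$ and agrees with $X$ almost everywhere on $E$. The increment of
$u_0$ along these geodesics in unit time is at most 1 and has mean 1. So
their lifts are lines calibrated by $u_0$, with the direction of $h_0$.

Extend the velocity field to a Lipschitz unit field $V$ near $\mathcal M$
and put $\Phi_t(x)=\exp_x(tV(x))$. This Lipschitz map is injective on
$\mathcal M$ and preserves ${\bf 1}_E\,dA$. By the area formula, its
Jacobian with respect to $dA$ is $\pm1$ at almost every $x\in E$, for all
rational $t$. If $V$ is differentiable at $x\in\mathcal M$, then $d\Phi_t$
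takes $V(x)$ to the velocity of the geodesic and takes the unit normal to a
Jacobi field. The Jacobian is the normal component $J(t)$ of this field,
which satisfies
$$
J''+KJ=0,\qquad J(0)=1,
$$
where $K$ is the Gaussian curvature. Thus $J\equiv1$ and $K(x)=0$ for
almost all $x\in E$. By continuity, $K=0$ on $\mathcal M$.

A closed set of this kind cannot have gaps (see Appendix A). So
$\mathcal M=\T$ and $K\equiv0$. Theorem 1 is proved.

\section{Metrics with a given jet}

It remains to prove part (b) of Theorem 2. We fix $\ell=N_0$, $c=N_1$, put
$t=\ell x_1+cx_2$, $y=x_2$, and consider the metrics (\ref{metric}) with
arbitrary smooth positive $\lambda$ on $\T$. The vector
$(b_2,\dots,b_n)\in\R^{n-1}$ will be called the {\it jet} of the metric. By
(\ref{legendre}) and (\ref{D}), we have to realize every point of the open
set
$$
\mathcal U=\{(b_2,\dots,b_n):\ b_2>0,\ D>0\}.
$$

\subsection{Waves}

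We call the metric a {\it wave} if $\lambda$ is a 1-periodic function of
$k_1x_1+k_2x_2$, where $k_1\ne0$ and $k_2\ne ck_1/\ell$ are integers. Then
$\lambda$ is a function of $y-rt$ with $r=k_1/(ck_1-\ell k_2)$. The number
$r$ can be made arbitrarily small, of either sign, without changing the
profile of the wave.

For a wave the eikonal equation can be solved explicitly. The form
$$
(1+r^2e)\,dt+r\sigma\,(dy-r\,dt)
$$
is closed for any constant $e$ and any function $\sigma$ of $y-rt$. It has
unit length if
\begin{equation}\label{wave}
e=\sigma+\frac{\sqrt{1-r^2\lambda\sigma^2}-1}{r^2}
=\sigma-\frac{\lambda\sigma^2}2+O(r^2\sigma^4).
\end{equation}
For small $e$ this determines $\sigma$. Put $w=\av\sigma$ and regard $e$ as
a function of $w$. The class of our form corresponds to
$$
p=rw,\qquad a=r^2(w-e),\qquad z=r\bigl(w-cr(w-e)\bigr).
$$
Consequently, for a fixed profile,
\begin{equation}\label{scale}
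b_k=-r^{2-k}\bigl(\epsilon_k+O(r)\bigr),\qquad r\to0,
\end{equation}
where $e=w+\sum_{k\ge2}\epsilon_kw^k$ is the series inverse to
\begin{equation}\label{parax}
w=\Bigl\langle\frac{1-\sqrt{1-2\lambda e}}\lambda\Bigr\rangle .
\end{equation}
Both $\epsilon_k$ and $b_k$ are polynomials in the moments
$\av{\lambda^j}$. We may therefore compute with non-negative step profiles
and approximate them afterwards by smooth positive ones.

We claim that {\it each $\epsilon_k$ with $k\ge5$ takes both signs}. Let
$\lambda=(1+\tau^2)^{-1}$, $\tau>0$, on a fraction $\nu$ of the period and
$\lambda=1$ elsewhere. At $\nu=0$ we have $e=w-w^2/2$. Differentiation of
(\ref{parax}) at fixed $w$ gives, with $\xi=1-w$,
$$
\frac{\p e}{\p\nu}\Big|_{\nu=0}=\sqrt{1+\tau^2}\ \xi\sqrt{\xi^2+\tau^2}
+\mbox{a quadratic polynomial in }\xi .
$$
The third derivative of $\xi\sqrt{\xi^2+\tau^2}$ is
$3\tau^4(\xi^2+\tau^2)^{-5/2}$. So for $k\ge3$ the number
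$\p_\nu\epsilon_k|_{\nu=0}$ is a positive multiple of
$(-1)^kH^{(k-3)}(1/\tau)$, where $H(s)=(1+s^2)^{-5/2}$. The function $H''$
changes sign on $(0,\infty)$. A function which changes sign and tends to
zero at infinity is not monotone, so all higher derivatives of $H$ change
sign there too. Taking $\nu$ small proves the claim.

\subsection{The convex hull of the jets of waves}

Let $\mathcal W$ be the set of jets of all waves. We show that its closed
convex hull contains $\mathcal U$.

Suppose that a linear function $\sum l_kb_k$ is bounded above on
$\mathcal W$, and let $k$ be the largest index with $l_k\ne0$. If $k\ge5$,
choose a profile with $l_k\epsilon_k<0$ and let $r\to+0$. By (\ref{scale})
the function tends to $+\infty$. So $k\le4$. By the separation theorem, the
closed convex hull of $\mathcal W$ is defined by conditions on
$b_2,b_3,b_4$ only.

For a wave, the function $q$ in (\ref{a34}) is $(\lambda-\Lambda)/(2r)$, as
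is seen from (\ref{wave}). Take $\lambda=0$ on a fraction $\nu$ of the
period and $\lambda=\Lambda/(1-\nu)$ elsewhere. Then $q$ is constant where
$\lambda\ne0$, and (\ref{a34}), (\ref{squares}) give
$$
a_3=\frac{\Lambda^2\nu}{2r(1-\nu)}\,,\qquad
D=\frac{\Lambda^2\nu}{8(1-\nu)}=\frac{ra_3}4\,.
$$
Given any $\Lambda>0$ and $a_3\ne0$, we can let $r\to0$ with the sign of
$a_3$ and adjust $\nu$. Hence the triples $(b_2,b_3,b_4)$ of waves
approximate every point of the surface $b_2>0$, $D=0$. For fixed $b_2$ this
surface is a parabola in the plane $(b_3,b_4)$, whose convex hull is the
region $D\ge0$.

Thus the open set $\mathcal U$ lies in the closed convex hull of
$\mathcal W$, and hence in the interior of its convex hull. Every point of
this interior is the jet of a metric built from rapidly oscillating waves
placed in parallel strips (see Appendix B). This completes the proof of
Theorem 2.

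\section{Concluding remarks}

We have seen that a finite jet of the stable norm at any one direction is
enough to recognize a flat two-torus, although finitely many of its values
are not \cite{MPS}. At a rational direction the distinction is made by the
single number $\Delta$, whose sign is the only new restriction on finite
jets.

The exponent 4 in Theorem 1 is sharp. The exponent 20 is what our count of
Farey fractions gives, and we do not know the best value for irrational
directions. Theorem 2 does not describe the infinite series
$\sum N_ks^k/k!$ which can occur, and the global realization problem remains
open. Our proofs use the smoothness of the metric and make no claim about
the continuous metrics considered in \cite{TY}.

\section{Appendices}

\subsection*{Appendix A}

The following statement of Denjoy type was used in Section 4.5.

\begin{itemize}
\item[]{\bf Proposition 2.} Let $\mathcal L\subset\R^2$ be a non-empty closed
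periodic set which is a union of disjoint lines with one irrational
asymptotic direction. If $K=0$ on $\mathcal L$, then $\mathcal L=\R^2$.
\end{itemize}

\paragraph{Proof.}
Suppose that $U$ is a component of the complement. It is a strip between
two lines $\gamma_1,\gamma_2$ of $\mathcal L$ (see \cite{B88}). Since the
direction is irrational, no non-zero lattice translation preserves
$\gamma_1$. So the translates of $U$ are disjoint and $U$ has finite area.
It follows that the distance from $\gamma_1(t)$ to $\gamma_2$ tends to zero
as $t\to+\infty$, for otherwise $U$ would contain infinitely many disjoint
half-disks of a fixed radius. Two geodesics which are close and do not cross
are almost parallel. Hence, in Fermi coordinates along $\gamma_1$, the line
$\gamma_2$ is for large $t$ a graph $y=w(t)>0$ with
\begin{equation}\label{area}
w\to0,\qquad w'\to0,\qquad\int^\infty w\,dt<\infty .
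\end{equation}

In these coordinates $g=G^2dt^2+dy^2$, where $G_{yy}=-KG$ and $G=1$, $G_y=0$
at $y=0$. The derivatives of $K$ are bounded near $\gamma_1$. Since
$K(t,0)=K(t,w(t))=0$, we have $K=O(w^2)$ and $K_t=O(w)$ for $0\le y\le w(t)$.
Integrating the equation for $G$ and its $t$-derivative, we get $G_y=O(w^3)$
and $G_t=O(w^3)$ in the same region. The equation of geodesics,
$$
w''=GG_y+\frac{G_t}G\,w'+\frac{2G_y}G\,w'^2,
$$
then gives $|w''|\le Cw^3$.

For small $\varepsilon>0$ let $t_\varepsilon$ be the last time at which
$w=\varepsilon$. On $[t_\varepsilon,\infty)$ we have $0<w\le\varepsilon$ and
$|w''|\le C\varepsilon^3$. Taylor's formula with the step $1/\varepsilon$
shows that $|w'|\le C'\varepsilon^2$ there. So $w\ge\varepsilon/2$ on an
interval of length $1/(2C'\varepsilon)$, and
$\int_{t_\varepsilon}^\infty w\,dt\ge1/(4C')$. Since $t_\varepsilon\to\infty$
as $\varepsilon\to0$, this contradicts (\ref{area}).

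\subsection*{Appendix B}

We keep the notation of Section 5.

\begin{itemize}
\item[]{\bf Proposition 3.} Every interior point $J_*$ of the convex hull of
$\mathcal W$ is the jet of a metric of the form (\ref{metric}).
\end{itemize}

\paragraph{Proof.}
Choose finitely many waves $\lambda_j(k^{(j)}\cdot x)$ such that $J_*$ is
interior to the convex hull of their jets. Let $\chi:(0,1)\to[0,1]$ be smooth
and compactly supported. Let $J_j$ be the average over $s\in(0,1)$ of the
jets of the waves $1+\chi(s)(\lambda_j-1)$. If $\chi=1$ outside a
sufficiently small set, then $J_*$ is also interior to the convex hull of
the $J_j$. So on a small closed ball around $J_*$ there are positive affine
functions $m_j(J)$ such that
$$
\sum_jm_j(J)=1,\qquad\sum_jm_j(J)\,J_j=J .
$$

For $J$ in this ball, divide the interval $0\le x_1\le1$ into consecutive
intervals of lengths $m_j(J)$, and let $\chi_j$ be $\chi$ rescaled to the
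$j$-th of them. For a large integer $L$ put
\begin{equation}\label{mix}
\lambda(x)=1+\sum_j\chi_j(x_1)\bigl(\lambda_j(L\,k^{(j)}\cdot x)-1\bigr).
\end{equation}
By the recursion (\ref{rec}), the jet of this metric depends continuously on
$J$. We are going to show that it equals $J+O(1/L)$, uniformly in the ball.
Then, for large $L$, Brouwer's theorem gives a point $J$ for which the jet is
exactly $J_*$.

First we construct an approximate solution of the eikonal equation. In the
$j$-th strip write $k=k^{(j)}$ and consider the closed form
\begin{align*}
\tilde\omega_z&=R(x_1,z)\,dx_1+(c+z)\,dx_2
+L^{-1}d\bigl[\phi(x_1,L\,k\cdot x,z)\bigr]\\
&=(R+L^{-1}\p_{x_1}\phi)\,dx_1+(c+z)\,dx_2+\p_\xi\phi\ k\cdot dx ,
\end{align*}
where $\phi(x_1,\xi,z)$ is 1-periodic in $\xi$ with zero mean. We expand $R$
and $\phi$ in powers of $1/L$ and solve $|\tilde\omega_z|_g^2=1$, treating
$x_1$ and $\xi$ as independent variables.

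In the leading order $x_1$ is a parameter, and we have the eikonal equation
for the wave $1+\chi_j(x_1)(\lambda_j-1)$. At $z=0$ it has the solution
$R=\ell$, $\phi=0$, with the linearization
$$
(\delta R,\delta\phi)\ \mapsto\ \frac2\ell\,
\bigl(\delta R+k_1\,\p_\xi\delta\phi\bigr).
$$
This operator is invertible because $k_1\ne0$. The implicit function theorem
gives a smooth leading term $(R_0,\phi_0)$ for $z$ in a fixed neighborhood of
zero. The linearization at this solution is still invertible, and it
determines all higher terms one after another. Near the edges of the strip
$\chi_j=0$. There $\phi_0=0$, the function $R_0$ is the one belonging to
$\lambda=1$, and all higher terms vanish. So the pieces fit together.

Truncating the expansion, we obtain for any fixed $P$ a smooth closed form
on $\T$ with
\begin{equation}\label{twoscale}
|\tilde\omega_z|_g^2=1+O(L^{-P}),\qquad
[\tilde\omega_z]=\bigl(\ell(1-\tilde b(z)),\ c+z\bigr).
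\end{equation}
Here $\ell(1-\tilde b)=\int_0^1R_0\,dx_1+O(1/L)$, together with all
derivatives in $z$. Thus the Taylor coefficients of $\tilde b$ of orders
$2,\dots,n$ form the vector $\sum m_jJ_j+O(1/L)=J+O(1/L)$.

We compare $\tilde\omega_z$ with the truncated formal solution $\omega_z$ of
Section 3.2 for the metric (\ref{mix}). The function (\ref{mix}) lies between
two positive constants, and its derivatives of order $i$ are $O(L^i)$. The
form $\omega_z$ is obtained from it by the normalization of $y$ and finitely
many differentiations, integrations and algebraic operations. Hence there is
an exponent $A$, depending only on $n$, such that
\begin{equation}\label{poly}
\omega_z=dt+O(L^A|z|),\qquad|\omega_z|_g^2=1+O(L^A|z|^{n+1}),\qquad|z|\le1 .
\end{equation}

Let $|z|\le\zeta:=L^{-A-1}$. Then both forms are $dt+O(1/L)$. Their classes
have the same second component, so $\omega_z-\tilde\omega_z=\beta\,dx_1+df$
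with a function $f$ on $\T$ and
$$
\beta=\ell\Bigl(\tilde b(z)-\sum_{i=2}^nb_iz^i\Bigr).
$$
At a critical point of $f$ we have
$|\omega_z|_g^2-|\tilde\omega_z|_g^2=\beta\,(2/\ell+O(1/L))$. Choose
$P=n(A+1)+1$. By (\ref{twoscale}) and (\ref{poly}), $\beta=O(\zeta^n/L)$.

The Taylor remainder of $\tilde b$ is $O(\zeta^{n+1})$, which is also
$O(\zeta^n/L)$. So the Taylor polynomial of $\tilde b$ of degree $n$ differs
from $\sum_{i=2}^nb_iz^i$ by $O(\zeta^n/L)$ on $[-\zeta,\zeta]$. Rescaling this
interval to $[-1,1]$, we see that the coefficients of the two polynomials
differ by $O(1/L)$. Hence $(b_2,\dots,b_n)=J+O(1/L)$, as required.

\begin{thebibliography}{99}

\bibitem{TY} H.V. Tran and Y. Yu, {\it Differentiability of effective fronts
in the continuous setting in two dimensions}, arXiv:2203.13807.

\bibitem{B88} V. Bangert, {\it Mather sets for twist maps and geodesics on
tori}, Dynamics Reported {\bf 1} (1988) 1--56.

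\bibitem{B94} V. Bangert, {\it Geodesic rays, Busemann functions and monotone
twist maps}, Calc. Var. PDE {\bf 2} (1994) 49--63.

\bibitem{M90} J. Mather, {\it Differentiability of the minimal average action
as a function of the rotation number}, Bol. Soc. Brasil. Mat. {\bf 21} (1990)
59--70.

\bibitem{MS} D. Massart and A. Sorrentino, {\it Differentiability of Mather's
average action and integrability on closed surfaces}, arXiv:0907.2055.

\bibitem{Hopf} E. Hopf, {\it Closed surfaces without conjugate points}, Proc.
Nat. Acad. Sci. USA {\bf 34} (1948) 47--51.

\bibitem{BI94} D. Burago and S. Ivanov, {\it Riemannian tori without conjugate
points are flat}, Geom. Funct. Anal. {\bf 4} (1994) 259--269.

\bibitem{BI95} D. Burago and S. Ivanov, {\it On asymptotic volume of tori},
Geom. Funct. Anal. {\bf 5} (1995) 800--808.

\bibitem{MNS} F.C. Marques, A. Neves and A. Sun, {\it Rigidity and
non-rigidity of the stable norm on $T^n$}, arXiv:2608.15376.

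\bibitem{Ng} H. Nguyen, {\it Minimal foliations, codimension-one stable norms,
and a question of Bangert}, arXiv:2608.18428.

\bibitem{MPS} E. Makover, H. Parlier and C. Sutton, {\it Constructing metrics
on a 2-torus with a partially prescribed stable norm}, Manuscripta Math.
{\bf 139} (2012) 515--534.

\bibitem{MM} S. Marvizi and R. Melrose, {\it Spectral invariants of convex
planar regions}, J. Diff. Geom. {\bf 17} (1982) 475--502.

\bibitem{Sib} K.F. Siburg, {\it The Principle of Least Action in Geometry and
Dynamics}, Lecture Notes in Math. {\bf 1844}, Springer, 2004.

\bibitem{He} M. Helfter, {\it Jet rigidity of Mather's $\beta$-function and
complexified KAM curves holomorphic in potential for analytic standard maps},
arXiv:2609.15617.

\bibitem{FKT} C. Fierobe, V. Kaloshin and F. Trujillo, {\it Rigidity of
Mather's $\beta$-function on a KAM set for analytic billiards-like maps and
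unique quasi-analytic continuation}, arXiv:2608.15401.

\bibitem{Fa} A. Fathi, {\it Th\'eor\`eme KAM faible et th\'eorie de Mather sur
les syst\`emes lagrangiens}, C. R. Acad. Sci. Paris {\bf 324} (1997)
1043--1046.

\bibitem{AABZ} M. Arcostanzo, M.-C. Arnaud, P. Bolle and M. Zavidovique,
{\it Tonelli Hamiltonians without conjugate points and $C^0$ integrability},
arXiv:1309.6076.

\bibitem{M87} J. Mather, {\it Modulus of continuity for Peierls's barrier},
in: Periodic Solutions of Hamiltonian Systems and Related Topics, Reidel,
1987, 177--202.

\bibitem{Man} R. Ma\~n\'e, {\it Generic properties and problems of minimizing
measures of Lagrangian systems}, Nonlinearity {\bf 9} (1996) 273--310.

\bibitem{FS} A. Fathi and A. Siconolfi, {\it Existence of $C^1$ critical
subsolutions of the Hamilton--Jacobi equation}, Invent. Math. {\bf 155} (2004)
363--388.

\bibitem{M91} J. Mather, {\it Action minimizing invariant measures for
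positive definite Lagrangian systems}, Math. Z. {\bf 207} (1991) 169--207.

\end{thebibliography}

\end{document}
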